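\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathbb N}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}

\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newenvironment{demo}{\noindent\textit{Proof:}}{\hfill$\Box$\medskip}

\title[The narrowest spectral bands]{The narrowest spectral bands of a periodic Schr\"odinger operator in the semiclassical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

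\begin{document}

\begin{abstract}
We study how narrow a spectral band of $-h^2\Delta+V$ can be when $V$ is a real periodic potential on $\R^d$ and the energy is bounded. The exponential lower bound $\ex^{-C/h}$, valid on the line, turns out to be false for smooth potentials in every dimension $d\geq2$. In the plane we find the law which replaces it. For a Lipschitz potential every band has width at least $\exp(-Ch^{-2})$, and this order is attained by isolated bands of uniformly smooth potentials. Even for one fixed smooth potential, $h^{-2}$ cannot be replaced by a prescribed function which is $o(h^{-2})$. In dimension $d\geq3$ the planar bound fails in turn: we construct isolated bands of width at most $\exp(-h^{-3+2/d+o(1)})$, and we prove the lower bound $\exp(-Ch^{-2d})$ for all bounded potentials.
\end{abstract}

\maketitle

\section{The model and the width of a band}

\noindent By a theorem of Thomas \cite{T}, a spectral band of a periodic Schr\"odinger operator never reduces to a point. In the semiclassical limit the low-lying bands owe their width to the tunnel effect between the wells, and one expects this width to be at least $\ex^{-C/h}$. This is so in dimension one, and for the first band in any dimension.
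\vskip 2mm

\noindent We show that for $d\geq2$ an excited band can be much narrower, because the tunneling amplitudes can cancel simultaneously up to a distance of $c/h$ periods. We also show that in the plane nothing worse can happen.

\subsection{The periodic Schr\"odinger operator}
Let $\Gamma$ be a lattice of $\R^d$, with dual lattice $\Gamma^*$, and let $V$ be real, bounded and $\Gamma$-periodic. We consider
$$H=-h^2\Delta+V\quad\mbox{on }L^2(\R^d),\qquad 0<h\leq1.$$
It is the direct integral over the quasimomentum $k$ of the operators $H(k)=h^2(D+k)^2+V$ on $L^2(\R^d/\Gamma)$, where $D=-\ii\nabla$ (see \cite{Ku,RS4}). Let $E^0(k)\leq E^1(k)\leq\ldots$ be the eigenvalues of $H(k)$ for real $k$. The $p$-th band is the range $[E^p_{\min},E^p_{\max}]$ of $E^p$.
\vskip 2mm

\noindent\textbf{Notation.} We set $\delta_p=E^p_{\max}-E^p_{\min}$ and $\gamma_p=E^{p+1}_{\min}-E^p_{\max}$, with $\gamma_{-1}=+\infty$. The $p$-th band is \emph{isolated} if $\gamma_{p-1}$ and $\gamma_p$ are positive. We also set
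$$\mathsf d(E)=\max_{k\in\R^d}\dist\big(E,\sigma(H(k))\big).$$
If $E$ belongs to the $p$-th band, then $\delta_p\geq\mathsf d(E)$. Thomas's theorem says that $\mathsf d(E)>0$.

\subsection{Lower bounds on the tunnel effect}
On the line, the widths of the low-lying bands were computed by Harrell \cite{Ha} for regular potentials. Boumaza and Lafitte \cite{BL} computed them for a sawtooth potential. They asked whether all the bands in the range of their potential have an exponential lower bound, and they proposed to go on to more general non-smooth potentials and to dimension two. These questions are our starting point.
\vskip 2mm

\noindent In higher dimension, the width of the first band is governed by the Agmon distance between the wells (Simon \cite{S}, Outassourt \cite{Ou}; see \cite{HS} for the interaction matrix). The lower bounds use the positivity of the ground state. Much less is known for excited states, even for two wells. Fefferman, Shapiro and Weinstein \cite{FSW1} raise this question and answer it for reflection symmetric wells at large separation. For the widths of resonances, on the other hand, there is a general lower bound $\ex^{-C/h}$, due to Burq \cite{Bu}.
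\vskip 2mm

\noindent Cancellations are known in two other settings. With a magnetic field, an exponentially small perturbation can suppress the tunneling between two wells \cite{FSW2}, and one fixed potential can do so for infinitely many values of the coupling \cite{BF}. Tight-binding models can have exactly flat bands \cite{Su,Li}. When such a model is realized by a potential, the neglected couplings give the band a positive width; see \cite{LP} for a numerical study.

\section{Notations and main results}

\subsection{Lower bounds for all the bands}
We begin with a quantitative form of Thomas's theorem.

\begin{theo}\label{thm_lower}
Let $K>0$ and $\|V\|_\infty\leq K$. Set $\alpha=1$ if $d=1$, $\alpha=2$ if $d=2$ and $\|\nabla V\|_\infty\leq K$, and $\alpha=2d$ otherwise. There is $C$, depending only on $\Gamma$ and $K$, such that
$$\forall h\in(0,1],\ \forall E\in[-K,K],\qquad \mathsf d(E)\geq\exp(-Ch^{-\alpha}).$$
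In particular $\delta_p\geq\exp(-Ch^{-\alpha})$ whenever $E^p_{\min}\leq K$.
\end{theo}

\noindent\textbf{Remark.} The case $d=1$ gives the exponential lower bound asked for in \cite{BL}. It also follows from classical estimates on the Hill discriminant, and we do not claim it as new. For $d\leq3$, some lower bound depending only on $\Gamma$ and $Kh^{-2}$ follows from the log-H\"older continuity of the density of states proved by Bourgain and Klein \cite{BK}. The main point of Theorem \ref{thm_lower} is the exponent $2$ in the plane, which we now show to be optimal.

\subsection{Superexponentially narrow bands}
Let $d\geq2$ and $\Gamma=3\Z^d$. We call a real potential \emph{admissible} if it is of the form
$$V(x)=v(x_1)+\dots+v(x_d)+U(x),$$
where:
\begin{enumerate}
\item $v\in C^\infty(\R)$ is $1$-periodic, $v(x)=x^2$ near $0$, and $0<v<1$ outside $\Z$;
\item $U\in C^\infty(\R^d)$ is $\Gamma$-periodic, $\supp U$ meets none of the lines parallel to the axes through the points of $\Z^d$, and $V(x)>\max_iv(x_i)$ on $\supp U$.
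\end{enumerate}
One may take $U=0$.
\vskip 2mm

\noindent\textbf{Notation.} We set $\Omega_2(h)=h^{-2}$ and $\Omega_d(h)=h^{-3+2/d}|\ln h|^{-2+2/d}$ for $d\geq3$.

\begin{theo}\label{thm_family}
Let $d\geq2$ and let $V$ be admissible. There are $c,h_0>0$ and admissible potentials $V_h$, $0<h<h_0$, such that:
\begin{enumerate}
\item $\|V_h-V\|_{C^N}\leq C_N\ex^{-c/h}$ for every $N$;
\item $-h^2\Delta+V_h$ has a band below the energy $\frac12$ for which
$$\delta_p\leq\exp\big(-c\,\Omega_d(h)\big),\qquad \min(\gamma_{p-1},\gamma_p)\geq\ex^{-2/h}.$$
\end{enumerate}
\end{theo}

\noindent Together with Theorem \ref{thm_lower}, this determines the order of the narrowest band in the plane, in every class of smoothness.

\begin{cor}\label{cor_sharp}
Let $N\geq1$ and $K>0$. Let $\underline\delta(h)$ be the infimum of $\delta_p$ over all real $\Z^2$-periodic $V$ with $\|V\|_{C^N}\leq K$ and all $p$ with $E^p_{\min}\leq K$. There are $c,C>0$ such that, for $h$ small,
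$$\exp(-Ch^{-2})\leq\underline\delta(h)\leq\exp(-ch^{-2}).$$
\end{cor}

\noindent The phenomenon does not require the potential to depend on $h$.

\begin{theo}\label{thm_fixed}
Let $d\geq2$ and let $\omega(h)>0$ tend to $0$ with $h$. Every $C^\infty$ neighborhood of an admissible potential contains a real smooth $\Gamma$-periodic $V$ with the following property. For a sequence of values of $h$ tending to $0$, $-h^2\Delta+V$ has a band below the energy $1$ for which
$$\delta_p\leq\exp\big(-\omega(h)\Omega_d(h)\big),\qquad \min(\gamma_{p-1},\gamma_p)\geq\ex^{-3/h}.$$
\end{theo}

\noindent\textbf{Remark.} If $\omega$ decays slowly, no bound $\delta_p\geq\ex^{-C/h}$ holds for this potential, so no finite action governs the widths of its bands. For $d\geq3$ no bound $\delta_p\geq\ex^{-C/h^2}$ holds either. We do not determine the optimal exponent for $d\geq3$. It lies between $3-2/d$ and $2d$.

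\subsection{Outline of the paper}
Theorem \ref{thm_lower} is proved in Section \ref{sec_lower}. If $H(k)-E$ is invertible, with suitable bounds, at a complex quasimomentum of size $\tau$, then $\mathsf d(E)\geq h^2\exp(-C\tau^d)$. Thomas's argument needs $\tau\sim h^{-2}$. In the plane, a complex eikonal equation lets us take $\tau\sim h^{-1}$.

For Theorem \ref{thm_family} we use a highly degenerate level of the harmonic wells. In Sections \ref{sec_prelim} and \ref{sec_reduction} we reduce $H$ to an operator on $\Z^d$ with many orbitals per site, and we show that the couplings between orbitals of the same site can be prescribed. In Section \ref{sec_narrow} we arrange the orbitals into a tree which carries a compactly supported state of the nearest-neighbor approximation. The tree meets all its translates by vectors of length at most $R$. Each meeting provides a free parameter, which we use to cancel one Fourier coefficient of the true dispersion relation. What remains is of size $\ex^{-cR/h}$. The estimates on Hermite functions are in Appendix \ref{sec_app}.

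\section{Lower bounds on the widths of the spectral bands}\label{sec_lower}

\noindent We set $Q=h^{-2}(V-E)$ and $L(k)=(D+k)^2+Q$ for $k\in\C^d$. We denote by $s_1\geq s_2\geq\ldots$ the singular values of a compact operator.

\subsection{From complex to real quasimomenta}
The next lemma plays the role of the determinant argument of Craig and Simon \cite{CS} for discrete operators.

\begin{lem}\label{lem_det}
Let $\tau\geq1$, $\|Q\|_\infty\leq\tau^2$ and $k_*=k'+\ii\kappa$ with $k',\kappa\in\R^d$, $|\kappa|\leq2\tau$. Assume that $L(k_*)$ is invertible and that, for some bounded periodic function $\varphi$,
\begin{equation}\label{eq_sv}
\forall j\geq1,\qquad s_j\big(\ex^{-\varphi}L(k_*)^{-1}\ex^{\varphi}\big)\leq A\tau^{-2}(1+\tau^d/j).
\end{equation}
Then $\dist(0,\sigma(L(k)))\geq\ex^{-C\tau^d}$ for some $k\in\R^d$, where $C=C(A,\Gamma)$.
\end{lem}

\begin{demo}
Let $\mu=40\tau^2$. For $|\mathrm{Im}\,k|\leq4\tau$ and $\xi\in\Gamma^*$ one has $|(\xi+k)^2+\mu|\geq|\xi+\mathrm{Re}\,k|^2+24\tau^2$. Hence $G(k)=\mu(L(k)+\mu)^{-1}$ exists and $s_j(G(k))\leq C\min(1,\tau^2j^{-2/d})$. By Weyl's inequalities, its eigenvalues $\nu_j$ satisfy $|\nu_j|\leq C$ and $\sum|\nu_j|^d\leq C\tau^d$. The regularized determinant (see \cite{Si})
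$$F(k)={\det}_d(1-G(k))=\prod_j\mathsf e(\nu_j),\qquad \mathsf e(\nu)=(1-\nu)\exp\Big(\sum_{1\leq l<d}\frac{\nu^l}{l}\Big),$$
is holomorphic in $k$. Since $|\mathsf e(\nu)|\leq\ex^{C|\nu|^d}$, we have $|F(k)|\leq\ex^{C\tau^d}$, and the same holds for any subproduct.

At $k=k_*$, the factors with $|\nu_j|\leq\frac12$ have a product of modulus at least $\ex^{-C\tau^d}$. There are $J\leq C\tau^d$ other factors, and each has modulus at least $c|1-\nu_j|$. The numbers $(1-\nu_j)^{-1}$ are the eigenvalues of $1+\mu\ex^{-\varphi}L(k_*)^{-1}\ex^{\varphi}$. By Weyl's inequalities and (\ref{eq_sv}), a product of $J$ of them has modulus at most
$$\prod_{j\leq J}C(1+\tau^d/j)\leq\ex^{C\tau^d}.$$
Thus $|F(k_*)|\geq\ex^{-C\tau^d}$.

The three lines theorem for $z\mapsto F(k'+z\kappa)$ on $0\leq\mathrm{Im}\,z\leq2$ now gives a real $k$ with $|F(k)|\geq\ex^{-C\tau^d}$. An eigenvalue $\lambda\in[-1,1]$ of $L(k)$ contributes a factor of modulus at most $C|\lambda|$ to $F(k)$. Hence $|\lambda|\geq\ex^{-C\tau^d}$.
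\end{demo}

\noindent To prove Theorem \ref{thm_lower}, it remains to verify (\ref{eq_sv}) with $\tau\leq Ch^{-\alpha/d}$.

\subsection{Bounded potentials}
If $d=1$, take $k_*=\ii\tau$ with $\tau=C/h$. Then $|(\xi+k_*)^2|\geq\tau^2\geq2\|Q\|_\infty$, so $\|L(k_*)^{-1}\|\leq2\tau^{-2}$.

If $d\geq2$, we follow \cite{T}. Fix $a\in\Gamma\setminus\{0\}$, and let $e=a/|a|$, $k'=\pi e/|a|$ and $k_*=k'+\ii\tau e$. For $\tau=Ch^{-2}$,
$$|\mathrm{Im}(\xi+k_*)^2|=2\tau|(\xi+k')\cdot e|\geq2\pi\tau/|a|\geq2\|Q\|_\infty.$$
So $s_j(L(k_*)^{-1})\leq2s_j((D+k_*)^{-2})$. Let $\lambda\geq1$. If $|(\xi+k_*)^2|\leq\tau^2/\lambda$, then $|\xi+k'|\leq2\tau$ and $|(\xi+k')\cdot e|\leq\tau/\lambda$. Such points $\xi$ lie on at most $C\tau/\lambda$ hyperplanes, so their number is at most $C\tau^d/\lambda$. This gives (\ref{eq_sv}) with $\varphi=0$.

\subsection{Lipschitz potentials in the plane}
We write $z=x_1+\ii x_2$ and $\Delta=4\partial\bar\partial$. Let $\tau=\Lambda/h$, where $\Lambda$ is a large constant depending on $\Gamma$ and $K$. Norms are taken over a period cell.

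We first solve a complex eikonal equation as a nonlinear $\bar\partial$ problem on the torus, in the manner of Melin and Sj\"ostrand \cite{MS}. Let $\mathsf B=\partial\bar\partial^{-1}$ be the periodic Beurling transform, extended by $0$ on the constants. It is bounded on the Banach algebra $W^{1,4}(\R^2/\Gamma)$, in which $Q/\tau^2$ has norm $\mathcal O(\Lambda^{-2})$. By the contraction principle, the equation $\varpi(1+\mathsf B\varpi)=Q/(4\tau^2)$ has a solution of norm $\mathcal O(\Lambda^{-2})$. Write $\varpi=\beta+\bar\partial g$ with $\beta\in\C$ and $g$ periodic, and set
$$\Phi=\tau(z+\beta\bar z+g),\qquad p=\partial\Phi,\qquad q=\bar\partial\Phi.$$
Since $Q$ is real,
\begin{equation}\label{eq_eik}
\begin{gathered}
4pq=4\bar p\bar q=Q,\\
\|p-\tau\|_\infty+\|q\|_\infty+\|\nabla p\|_{L^4}+\|\nabla q\|_{L^4}\leq C\Lambda^{-2}\tau.
\end{gathered}
\end{equation}
We have $\Phi=(-\kappa+\ii\ell)\cdot x+\tau g$ with $\kappa,\ell\in\R^2$ and $|\kappa|\leq2\tau$. Choose $k'\in\R^2$ such that both $k'\pm\ell$ are at distance at least $c(\Gamma)>0$ from $\Gamma^*$. Set $k_*=k'+\ii\kappa$ and $\varphi=\tau\,\mathrm{Re}\,g$.

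Let $w\in H^2(\R^2/\Gamma)$, $f=\ex^{-\varphi}L(k_*)\ex^{\varphi}w$ and $u=\ex^{\ii k'\cdot x+\mathrm{Re}\,\Phi}w$. Then $|f|=\ex^{-\mathrm{Re}\,\Phi}|(-\Delta+Q)u|$. As $|p-\bar q|\geq\tau/2$, the equations
$$u=\ex^{\Phi}a+\ex^{\bar\Phi}b,\qquad \partial u=p\,\ex^{\Phi}a+\bar q\,\ex^{\bar\Phi}b$$
define $a,b\in H^1_{\mathrm{loc}}$. These are Bloch functions with the real quasimomenta $k'-\ell$ and $k'+\ell$. Applying $\partial$ to the first equation and $\bar\partial$ to the second, and using (\ref{eq_eik}), we find
$$\ex^{\Phi}\partial a+\ex^{\bar\Phi}\partial b=0,\qquad (-\Delta+Q)u=-4\big(\ex^{\Phi}\bar\partial(pa)+\ex^{\bar\Phi}\bar\partial(\bar qb)\big).$$
By the first identity and Parseval's formula, $\partial a$, $\bar\partial a$, $\partial b$ and $\bar\partial b$ have the same $L^2$ norm $X$. By the choice of $k'$, the $H^1$ and $L^4$ norms of $a$ and $b$ are at most $CX$. The second identity then gives, for $\Lambda$ large,
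$$\tfrac14\|f\|\geq\|p\bar\partial a\|-\|\bar q\bar\partial b\|-\|\nabla p\|_{L^4}\|a\|_{L^4}-\|\nabla q\|_{L^4}\|b\|_{L^4}\geq\tfrac12\tau X.$$
Hence $L(k_*)$ is injective, and so invertible, since it has compact resolvent.

Moreover $w=\ex^{-\ii k'\cdot x}(\ex^{\ii\,\mathrm{Im}\,\Phi}a+\ex^{-\ii\,\mathrm{Im}\,\Phi}b)$, and the maps $f\mapsto a$ and $f\mapsto b$ have norm at most $C/\tau$ from $L^2$ to $H^1$. The embedding of $H^1$ in $L^2$ of a cell has singular values $\mathcal O(j^{-1/2})$. So the map $f\mapsto w$ satisfies $s_j\leq C\tau^{-1}j^{-1/2}\leq C\tau^{-2}(1+\tau^2/j)$. This is (\ref{eq_sv}), and Theorem \ref{thm_lower} is proved.

\section{Preliminaries to the construction of narrow bands}\label{sec_prelim}

\noindent From now on $d\geq2$, $V$ is admissible, and $|\cdot|$ denotes the $\ell^1$ norm on $\Z^d$.

\subsection{Control of a degenerate level}
Given $\mu\in(0,1)$, we set
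$$n=\lfloor\mu/h\rfloor\ \mbox{ if }d=2,\qquad n=\lfloor\mu/(h|\ln h|)\rfloor\ \mbox{ if }d\geq3.$$
The level $E=(2n+d)h$ of $-h^2\Delta+|x|^2$ is indexed by $\cJ=\{j\in\N^d:|j|=n\}$. With $n'=\lfloor n/(2d)\rfloor$, let
\begin{align*}
\cJ_1&=\{j\in\cJ:\ j_i<n'\mbox{ for all }i<d\},\\
\cJ_2&=\{j\in\cJ:\ n'\leq j_i<2n'\mbox{ for all }i<d\}.
\end{align*}
Both sets have $(n')^{d-1}$ elements. The normalized Hermite functions $\phi_j$ are given by
\begin{equation}\label{eq_gen}
\sum_{j\geq0}\phi_j(y)\frac{z^j}{\sqrt{j!}}=\pi^{-1/4}\exp\Big(-\frac{y^2}2+\sqrt2\,zy-\frac{z^2}2\Big).
\end{equation}
Cauchy's inequality on $|z|=\sqrt j$ and the relation $\phi_j'=\sqrt{2j}\,\phi_{j-1}-y\phi_j$ give, for $j\leq n$ and $y\in\R$,
\begin{equation}\label{eq_herm}
|\phi_j(y)|+|\phi_j'(y)|\leq C(|y|+\sqrt n)\exp\big(-y^2/2+\sqrt{2n}\,|y|+n/2\big).
\end{equation}

\begin{prop}\label{prop_well}
There is $C_0=C_0(d)$ such that, for every $\mu\in(0,1)$ and $h$ small, there is a real $w\in C_0^\infty((\sqrt h,2\sqrt h))$ with the following properties.
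\begin{enumerate}
\item $\|w\|_{C^N}\leq C_N\ex^{-\mu/(4h)}$ for every $N$.
\item For $0\leq j\leq n$, the operator $-h^2\partial_x^2+x^2+w$ has a real normalized eigenfunction $f_j$ with eigenvalue $\lambda_j=(2j+1)h$. On each half-line $\pm x\geq2\sqrt h$, $f_j$ is $h^{-1/4}\phi_j(x/\sqrt h)$ times a constant in $[\frac12,2]$.
\item For $j\in\cJ$ let $f_j=f_{j_1}\otimes\dots\otimes f_{j_d}$. Let $M$ be a real symmetric matrix on $\cJ$ whose off-diagonal entries vanish outside $(\cJ_1\times\cJ_2)\cup(\cJ_2\times\cJ_1)$. There is a real smooth function $W_M$, linear in $M$ and supported in $[\sqrt h/2,3\sqrt\mu]^d$, such that
$$\forall j,l\in\cJ,\ \int W_Mf_jf_l=M_{jl},\qquad\|W_M\|_{C^N}\leq C_N\ex^{C_0\mu/h}\|M\|.$$
\end{enumerate}
\end{prop}

\noindent The proof is given in Appendix \ref{sec_app}. For $d=2$ one takes $w=0$. We also write $w$ for the $1$-periodization of $w$.

\subsection{Constants and weighted estimates}
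Fix $r\in(0,\frac14)$ such that $v(x)=x^2$ on $[-r,r]$ and such that every point of $\supp U$ has at least two coordinates at distance at least $r$ from $\Z$. We set
$$s=\frac{r^2}{10},\qquad\eps=\ex^{-s/(100h)},\qquad S=\int_0^1\sqrt v,\qquad t=\ex^{-S/h}.$$
Since $r^2\leq S<1$, we have $\ex^{-1/h}\leq t\leq\eps^{1000}$. For $\rho>0$ let
$$\varphi(x)=\int_0^x\sqrt{(v-\rho^2)_+}.$$
Fix $\rho<s/200$ so small that $v\geq\rho^2$ outside $[-\rho,\rho]+\Z$ and $\varphi(1)\geq S-s/100$. Set $z_0=\rho^2/(32d)$. Next fix $\mu$, small in terms of $r$, $\rho$ and $d$; in particular $3\mu<z_0$, $3\sqrt\mu<r$ and $C_0\mu<s/200$. Finally $h$ is small. Any fixed power of $1/h$ is then smaller than $1/\eps$, and we use this without comment.
\vskip 2mm

\noindent\textbf{Notation.} A \emph{weight} is a bounded Lipschitz function $\Phi$ of one coordinate such that $|\Phi'|\leq\varphi'$. For an operator $Z$ between spaces of square summable functions on $\R^e$ or $\Z^e$, $e\in\{1,d\}$, we set
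$$\|Z\|_*=\sup_\Phi\|\ex^{\Phi/h}Z\ex^{-\Phi/h}\|.$$
This norm is submultiplicative and invariant under adjoints. For an operator on $\Z^e$, truncations of $\pm\varphi(x_i)$ give
\begin{equation}\label{eq_decay}
\|Z_{ab}\|\leq\|Z\|_*\,(t/\eps)^{|a-b|_\infty}.
\end{equation}

\begin{lem}\label{lem_res}
Let $P=-h^2\Delta+\mathcal V+Y_0$ on $\R^e$, with $Y_0$ real and $\|Y_0\|_\infty\leq h^2$. Here either $e=1$ and $\mathcal V=v$, or $e=d$ and $\mathcal V=\sum v(x_i)+\vartheta U$ with $\vartheta\in[0,1]$. If $|z|\leq z_0$ and $\dist(z,h(2\N+e))\geq h/2$, then $z\notin\sigma(P)$ and $\|(P-z)^{-1}\|_*\leq C/h$.
\end{lem}

\begin{demo}
Let $\Phi$ be a weight, $u\in H^2$, $\tilde u=\ex^{\Phi/h}u$ and $\tilde f=\ex^{\Phi/h}(P-z)u$. On each ball $B(a,\rho)$, $a\in\Z^e$, $\Phi$ is constant and $\mathcal V=|x-a|^2$. Since $\mathcal V\geq\max_iv(x_i)$, outside the balls $B(a,\rho/4)$ we have
$$\mathcal V-|\nabla\Phi|^2\geq\min(\mathcal V,\rho^2)\geq2z_0.$$
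Let $\chi_1$ be a periodic cutoff, equal to $0$ on these balls and to $1$ outside the balls $B(a,\rho/2)$. We use Agmon's identity
$$\mathrm{Re}\langle(P-z)u,g^2u\rangle=\|h\nabla(gu)\|^2+\int\big((\mathcal V+Y_0-\mathrm{Re}\,z)g^2-h^2|\nabla g|^2\big)|u|^2$$
with $g=\chi_1\ex^{\Phi/h}$. As $\nabla\chi_1\cdot\nabla\Phi=0$, it gives, for all $|z|\leq z_0$,
\begin{equation}\label{eq_outer}
\|\chi_1\tilde u\|+\|h\nabla(\chi_1\tilde u)\|\leq C\|\tilde f\|+Ch\|\tilde u\|.
\end{equation}
Let $\chi_2$ be a periodic cutoff supported in the balls $B(a,\rho)$ and equal to $1$ near the closed balls of radius $\rho/2$. The resolvent of the harmonic oscillator at $z$ has norm at most $2/h$, and (\ref{eq_outer}) controls $[h^2\Delta,\chi_2]\tilde u$. Thus
$$\|\chi_2\tilde u\|\leq Ch^{-1}\big(\|\tilde f\|+h^2\|\tilde u\|\big).$$
Adding the two estimates, $\|\tilde u\|\leq Ch^{-1}\|\tilde f\|$. Since $P$ is self-adjoint, the lemma follows.
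\end{demo}

\subsection{The one-dimensional bands}
Let $P_1=-h^2\partial_x^2+v+w$.

\begin{lem}\label{lem_1d}
For $0\leq j\leq n$ there is an isometry $J_j$ from $\ell^2(\Z)$ onto the spectral subspace of $P_1$ for $(\lambda_j-h,\lambda_j+h)$, which commutes with translations and with complex conjugation. With $T_j=J_j^*(P_1-\lambda_j)J_j$, one has:
\begin{enumerate}
\item $\|J_j\|_*\leq3$ and $\|T_j\|_*\leq h^2$;
\item $\|T_j\|$, $\|J_j\mathbf 1_{\{0\}}-f_j\|$ and $\|\mathbf 1_{\{\dist(x,\Z)\geq r\}}J_j\|$ are at most $3\eps^{100}$;
\item $\eps t\leq|(T_j)_{01}|\leq t/\eps$.
\end{enumerate}
\end{lem}

\begin{demo}
Let $\chi\in C_0^\infty((-r,r);[0,1])$ be equal to $1$ on $[-r/2,r/2]$. Let $B$ be the isometry which maps $\mathbf 1_{\{a\}}$ to $(\chi f_j)(\cdot-a)/\|\chi f_j\|$. For $|x|\leq r$, a weight satisfies $|\Phi(x)-\Phi(0)|\leq(x^2-\rho^2)_+/2$. Hence (\ref{eq_herm}) gives, for $\mu$ small,
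$$\|B\|_*\leq2,\qquad\|(P_1-\lambda_j)B\|_*\leq\ex^{-\rho^2/(4h)},$$
$$\|(P_1-\lambda_j)B\|+\|B\mathbf 1_{\{0\}}-f_j\|\leq\ex^{-r^2/(9h)}.$$
Write the spectral projection $\Pi_j$ as a Riesz integral over $|z-\lambda_j|=h$. By Lemma \ref{lem_res}, in either of the two norms, $\Pi_jB-B$ is bounded by $C/h$ times $(P_1-\lambda_j)B$. So $G=B^*\Pi_jB$ is equally close to $1$, and we set $J_j=\Pi_jBG^{-1/2}$. Then $T_j=J_j^*(P_1-\lambda_j)BG^{-1/2}$. This gives (1) and the first two bounds of (2). For the third we use the weight $\varphi(\min(\dist(x,\Z),r))$, which vanishes on $\Z$ and exceeds $s$ where $\dist(x,\Z)\geq r$.

We check that $J_j$ is onto. Let $u=\Pi_ju$ with $B^*u=0$. By Lemma \ref{lem_res}, $\|(P_1-\lambda_j)u\|\leq h\|u\|/2$, so the left side of (\ref{eq_outer}), with $\Phi=0$, is $\mathcal O(h)\|u\|$. Each $\chi(\cdot-a)u$ is orthogonal to $f_j(\cdot-a)$, and the other eigenvalues of $-h^2\partial_x^2+x^2+w$ are at distance at least $2h-h^2$ from $\lambda_j$. Summing over $a$ gives $\|u\|\leq(\frac14+Ch)\|u\|$, so $u=0$.

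The upper bound in (3) is (\ref{eq_decay}). For the lower bound, let $P_1u=zu$ with $|z|\leq\rho^2$, and let $\varpi=\sqrt{v+2\rho^2}$. The function $\mathcal N=\varpi^2|u|^2+|hu'|^2$ satisfies $\mathcal N'\leq(C+2\varpi/h)\mathcal N$. So the Hill discriminant is $\mathcal O(\ex^{(S+2\rho)/h})$ for $|z|\leq\rho^2$. By Cauchy's inequality, so is its derivative for $|z|\leq\rho^2/2$. The discriminant varies by $4$ over a band. Hence the spectrum of $T_j$ has diameter at least $c\,\ex^{-(S+2\rho)/h}\geq5\eps t$. On the other hand $T_j$ is a real symmetric convolution, so by (\ref{eq_decay}) this diameter is at most $4|(T_j)_{01}|+C(t/\eps)^2$. This proves (3).
\end{demo}

\section{Reduction to an operator on the lattice}\label{sec_reduction}

\noindent Let $H_0=-h^2\Delta+\sum(v+w)(x_i)$. The isometries $J_{j_1}\otimes\dots\otimes J_{j_d}$, $j\in\cJ$, form an isometry
$$J:\ell^2(\Z^d;\C^{\cJ})\to L^2(\R^d).$$
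By Lemmas \ref{lem_res} and \ref{lem_1d}, the spectrum of $P_1$ below $\lambda_n+3h/2$ is within $3\eps^{100}$ of $\{\lambda_0,\dots,\lambda_n\}$. So the range of $J$ is the spectral subspace of $H_0$ for $(E-h,E+h)$. We have $(H_0-E)J=JT$, where $T$ is diagonal in $j$ and acts as the sum of the $T_{j_i}$, each in its own variable.

Let $T^{(1)}$ be the nearest-neighbor part of $T$. It couples $(a,j)$ only to the $(a\pm e_i,j)$, with real coefficients of modulus in $[\eps t,t/\eps]$. For a $3\Z^d$-periodic operator $Z$ on $\ell^2(\Z^d;\C^\cJ)$, the Floquet matrix is
$$Z(k)_{aa'}=\sum_{b\equiv a'\bmod 3}Z_{ab}\,\ex^{\ii k\cdot(b-a)},\qquad a,a'\in(\Z/3\Z)^d.$$
We shall use Ostrowski's theorem \cite[Theorem 4.5.9]{HJ}. If $A$ is Hermitian and $Z$ is invertible, the ordered eigenvalues of $Z^*AZ$ are those of $A$ multiplied by numbers lying between the extreme eigenvalues of $Z^*Z$.

\begin{prop}\label{prop_red}
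Let $\mathcal K_a\subset\cJ_1$ depend only on $a\in\Z^d$ modulo $3$. Let $\mathfrak X$ be the set of the $3\Z^d$-periodic families $X=(X_a)$ of real symmetric matrices on $\mathcal K_a$ with $\|X_a\|\leq1$. To each $X\in\mathfrak X$ one can associate a potential $W$ and a real symmetric $3\Z^d$-periodic operator $\cB$, norm continuous in $X$, such that:
\begin{enumerate}
\item $V+\sum w(x_i)+W$ is admissible and $\|W\|_{C^N}\leq C_N\eps^{49}$;
\item $\cB_{aa}=\cB_a'\oplus\cB_a''$ on $\C^{\mathcal K_a}\oplus\C^{\cJ\setminus\mathcal K_a}$, with
$$\|\eps^{-90}\cB_a'-X_a\|\leq\tfrac12,\qquad\|\eps^{-50}\cB_a''-1\|\leq\eps^{47};$$
\item $\|(\cB-T^{(1)})_{ab}\|\leq t\,\eps^{18|a-b|_\infty}$ for $a\neq b$;
\item for $H=H_0+U+W$ and $k$ real, the eigenvalues of $H(k)-E$ in $(-h,h)$ are those of $\cB(k)$ multiplied by numbers in $[\frac12,2]$.
\end{enumerate}
\end{prop}

\begin{demo}
Proposition \ref{prop_well} does not couple two orbitals of $\cJ_1$ directly, so we couple them through $\cJ_2$. Let $\iota:\C^{\mathcal K_a}\to\C^{\cJ\setminus\mathcal K_a}$ be the isometry induced by a bijection $\cJ_1\to\cJ_2$. We set
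$$M_a=\begin{pmatrix}\eps^{90}&\eps^{70}(1-X_a/2)\iota^*\\ \eps^{70}\iota(1-X_a/2)&\eps^{50}\end{pmatrix},\qquad W=\sum_{a\in\Z^d}W_{M_a}(\cdot-a).$$
The bound on $W$ follows from Proposition \ref{prop_well}. The new potential is admissible with $v+w$ and $U+W$ in place of $v$ and $U$. Indeed, on $\supp U$ the required inequality has a fixed margin, and on $\supp W$ we have $U=0$ and $(v+w)(x_i)\geq h/5$ for all $i$. This proves (1).

Let $Y=U+W$. For each $i$ we have $|U|\leq C\sum_{i'\neq i}\mathbf 1_{\{\dist(x_{i'},\Z)\geq r\}}$. For a weight depending on $x_i$, we apply Lemma \ref{lem_1d}(1) in the variable $x_i$ and Lemma \ref{lem_1d}(2) in the variable $x_{i'}$. This yields
\begin{equation}\label{eq_YJ}
\|UJ\|_*\leq h^{-C}\eps^{100},\qquad\|YJ\|_*\leq h^{-C}\eps^{49}.
\end{equation}
Let $\Pi$ be the spectral projection of $H$ for $(E-h,E+h)$, and let
$$\mathcal G=J^*\Pi J,\qquad\cA=J^*(H-E)\Pi J.$$
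Using the resolvent identity twice, we get
$$\mathcal G=1+\frac1{2\pi\ii}\oint_{|\zeta|=h}\Theta(\zeta)\,\dd\zeta,\qquad\cA=T+\frac1{2\pi\ii}\oint_{|\zeta|=h}\zeta\,\Theta(\zeta)\,\dd\zeta,$$
where
$$\Theta(\zeta)=(T-\zeta)^{-1}J^*\big(Y-Y(H-E-\zeta)^{-1}Y\big)J(T-\zeta)^{-1}.$$
These operators are real and continuous in $X$. Since $\|T\|_*\leq dh^2$, Lemma \ref{lem_res} and (\ref{eq_YJ}) give
\begin{equation}\label{eq_AT}
\|\mathcal G-1\|+\|\cA-T\|_*\leq\eps^{48}.
\end{equation}
Since $\|T\|\leq C\eps^{100}$, they also give $\|\cA-J^*WJ\|\leq h^{-C}\eps^{98}$. By Lemma \ref{lem_1d}(2) and the choice of $W$, we deduce
\begin{equation}\label{eq_AM}
\|\cA_{aa}-M_a\|\leq\eps^{97}.
\end{equation}

Write $\cA_{aa}$ in blocks $A_{11},A_{12},A_{21},A_{22}$ like $M_a$. Let $\mathcal S$ act at the site $a$ by
$$\begin{pmatrix}1&0\\-A_{22}^{-1}A_{21}&1\end{pmatrix}=1+\mathcal O(\eps^{20}),$$
and set $\cB=\mathcal S^*\cA\mathcal S$. Then $\cB_{aa}$ is block diagonal and $\cB_a''=A_{22}$. By (\ref{eq_AM}),
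$$\cB_a'=A_{11}-A_{12}A_{22}^{-1}A_{21}=\eps^{90}\big(X_a-\tfrac14X_a^2\big)+\mathcal O(\eps^{97}).$$
This proves (2).

As $\mathcal S$ commutes with the weights, (\ref{eq_AT}) gives $\|\cB-T\|_*\leq\eps^{20}$ and $\|\cB\|_*\leq1$. We obtain (3) by applying (\ref{eq_decay}) to $\cB-T$ when $|a-b|_\infty=1$, and to $\cB$ when $|a-b|_\infty\geq2$.

By Lemma \ref{lem_res}, $E\pm h\notin\sigma(H_0+\vartheta Y)$ for $0\leq\vartheta\leq1$. So the fiber $\Pi(k)$ has rank $3^d\#\cJ$, as for $H_0$. By (\ref{eq_AT}), $\Pi J\mathcal G^{-1/2}$ is then unitary onto the range of $\Pi$ in each fiber. It transforms $H-E$ into $\mathcal G^{-1/2}\cA\mathcal G^{-1/2}$, and (4) follows from Ostrowski's theorem.
\end{demo}

\section{Narrow spectral bands in the semiclassical regime}\label{sec_narrow}

\subsection{A tree which meets its translates}

\begin{lem}\label{lem_tree}
For every integer $R\geq1$ there is a set $\cT\subset\Z^d$ containing $0$, with $\#\cT\leq CR^{d/2}$, such that:
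\begin{enumerate}
\item each $b\in\cT\setminus\{0\}$ has a parent $b^-\in\cT$ with $|b-b^-|=1$ and $|b^-|=|b|-1$;
\item each $m\in\Z^d$ with $|m|\leq R$ can be written $m=a(m)-b(m)$, with $a(m),b(m)\in\cT$, $|a(m)|+|b(m)|=|m|$ and $a(-m)=b(m)$.
\end{enumerate}
\end{lem}

\begin{demo}
Write the points of $\Z^d$ as $(x,y,z)$, with $x,y\in\Z^{\lfloor d/2\rfloor}$, $z\in\Z$ if $d$ is odd and $z=0$ if $d$ is even. Let $q=\lceil\sqrt R\,\rceil$. Take for $\cT$ the points of norm at most $R$ of the form $(0,0,z)$, or $(x,0,z)$ with $|z|<q$, or $(0,y,z)$ with $z\in q\Z$. The parent is obtained by shortening $x$ or $y$ if one of them is not zero, and $z$ otherwise.

For $m=(x,y,z)$, write $z=z'+z''$ with $|z'|<q$, $z''\in q\Z$ and $z'z''\geq0$. Take $a(m)=(x,0,z')$ and $b(m)=(0,-y,-z'')$. We do this for one element of each pair $\pm m$, and we exchange the two points for the other.
\end{demo}

\noindent In the plane, $\cT$ is a cross. We take $R=\lfloor cn^{2-2/d}\rfloor$, with $c$ so small that there is an injection $b\mapsto j(b)$ from $\cT$ to $\cJ_1$. Among the states $(a,j)\in(\Z/3\Z)^d\times\cJ$, we call \emph{active} the states
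$$\alpha_b=(b,j(b))\quad(b\in\cT),\qquad\beta_b=(b^-,j(b))\quad(b\in\cT\setminus\{0\}),$$
and \emph{idle} all the others. We apply Proposition \ref{prop_red} with $\mathcal K_a=\{j:(a,j)\mbox{ is active}\}$.

The only neighbor of $b^-$ which is congruent to $b$ or $b^-$ modulo $3$ is $b$. So the only entries of $T^{(1)}(k)$ between active states are
$$T^{(1)}(k)_{\beta_b\alpha_b}=t_b\,\ex^{\ii k\cdot(b-b^-)},\qquad t_b\in\R,\quad\eps t\leq|t_b|\leq t/\eps,$$
and their conjugates.

\subsection{The flat model}
Let $\eta=\eps^{1/d}$. Let $\Xi$ be the set of the real families $\xi=(\xi_m)$, indexed by the $m\in3\Z^d$ with $|m|\leq R$, such that $\xi_{-m}=\xi_m$ and $|\xi_m|\leq\eps^{10}$. We define a real symmetric matrix $Z(\xi)$ on the active states by
$$Z_{\beta_b\alpha_{b^-}}=Z_{\alpha_{b^-}\beta_b}=-\eta t_b,\qquad Z_{\alpha_{a(m)}\alpha_{b(m)}}=t\xi_m,$$
its other entries being zero. It only couples states at the same site. Its blocks satisfy $\|Z_a(\xi)\|\leq h^{-C}t/\eps\leq\eps^{90}/2$.

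For $(X,\xi)\in\mathfrak X\times\Xi$, let $\tilde\cB$ be the operator obtained from $\cB$ by replacing each $\cB_a'$ with $Z_a(\xi)$. Let $\cD$ be the diagonal matrix equal to $t^{-1/2}$ on $\alpha_b$, to $t^{1/2}/t_b$ on $\beta_b$ and to $\eps^{-25}$ on the idle states. Its entries have modulus between $1$ and $t^{-1/2}\eps^{-1}$. We write
$$\cD\tilde\cB(k)\cD=\cM(k)+\mathcal C+\mathcal E(k).$$
Here $\mathcal C$ has the entries $\mathcal C_{\alpha_{a(m)}\alpha_{b(m)}}=\xi_m$. The Hermitian matrix $\cM$ is the identity on the idle states, and its only other entries are
$$\cM_{\beta_b\alpha_b}=\ex^{\ii k\cdot(b-b^-)},\qquad\cM_{\beta_b\alpha_{b^-}}=-\eta$$
and their conjugates. The matrix $\mathcal E$ is the rest.
\vskip 2mm

\noindent\textbf{Notation.} For $g(k)=\sum_{m\in\Z^d}g_m\ex^{\ii k\cdot m}$ we set $\|g\|_\eta=\sum|g_m|\eta^{-|m|}$. For a matrix, $\|\cdot\|_\eta$ is the sum of the norms of its entries. This norm is submultiplicative. A hat means that the index $\alpha_0$ is deleted.
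\vskip 2mm

There are three contributions to $\mathcal E$. Since $\eta^{-|m|}\leq\eps^{-|m|_\infty}$, the terms of Proposition \ref{prop_red}(3) contribute at most $h^{-C}\eps^{15}$. The entries of $T^{(1)}$ involving an idle state contribute at most $h^{-C}t^{1/2}\eps^{-28}$. The blocks $\cB_a''$ contribute at most $h^{-C}\eps^{47}$. With $\cY=\mathcal C+\mathcal E$, we thus have
\begin{equation}\label{eq_E}
\|\mathcal E\|_\eta\leq\eps^{14},\qquad\|\cY\|_\eta\leq\eps^9.
\end{equation}

There is one more state $\alpha$ than there are states $\beta$, so $\cM$ has a flat band, by the mechanism of \cite{Su,Li}. Explicitly, $\cM\psi=0$ for the vector $\psi(k)$ whose only non-zero components are
$$\psi_{\alpha_b}=\eta^{|b|}\ex^{-\ii k\cdot b}.$$
Each of them has norm $1$.

To invert $\hat\cM$ we solve $\ex^{\ii k\cdot(b-b^-)}x_b-\eta x_{b^-}=y_b$ with $x_0=0$. The solution is
$$x_b=\sum_{b'}\eta^{|b|-|b'|}\,\ex^{\ii k\cdot((b')^--b)}\,y_{b'},$$
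where $b'$ runs over $b$ and its ancestors other than $0$. Each coefficient has norm at most $\eta^{-1}$. The inverse of $\hat\cM$ is made of this matrix, its adjoint and an identity block. Hence $\|\hat\cM^{-1}\|_\eta\leq\eps^{-2}$, and by (\ref{eq_E}),
\begin{equation}\label{eq_inv}
\|(\hat\cM+\hat\cY)^{-1}\|_\eta\leq2\eps^{-2}.
\end{equation}

\subsection{Cancellation of the dispersion}
We now tune the parameters by a fixed point argument. The idea of carrying a spectral property from a graph to a differential operator in this way goes back to Colin de Verdi\`ere \cite{CdV}.
\vskip 2mm

\begin{demo} (of Theorem \ref{thm_family}).
Let $F(k)$ be the Schur complement of $\hat\cM+\hat\cY$ in $\cM+\cY$. It is a scalar function. It does not change if the basis vector of index $\alpha_0$ is replaced with $\psi$. Since $\cM\psi=0$,
$$F=\psi^*\mathcal C\psi+F',\qquad F'=\psi^*\mathcal E\psi-(\widehat{\cY\psi})^*(\hat\cM+\hat\cY)^{-1}\widehat{\cY\psi}.$$
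By Lemma \ref{lem_tree}(2), (\ref{eq_E}) and (\ref{eq_inv}),
\begin{equation}\label{eq_F}
\psi^*\mathcal C\psi=\sum_m\xi_m\eta^{|m|}\ex^{\ii k\cdot m},\qquad\|F'\|_\eta\leq h^{-C}(\eps^{14}+\eps^{16})\leq\eps^{10}.
\end{equation}
An entry between the sites $a$ and $a'$ has real Fourier coefficients, and frequencies congruent to $a'-a$ modulo $3$. Products and inverses keep these properties, and $F$ is real for real $k$. So $F'_m$ is real, even in $m$, and zero outside $3\Z^d$.

Consider the map
$$X_a\mapsto X_a-\eps^{-90}\big(\cB_a'-Z_a(\xi)\big),\qquad\xi_m\mapsto-\eta^{-|m|}F'_m.$$
It is continuous. By Proposition \ref{prop_red}(2) and (\ref{eq_F}), it sends the compact convex set $\mathfrak X\times\Xi$ into itself. By Brouwer's theorem it has a fixed point. At this point $\tilde\cB=\cB$, and $F_m=0$ for all $|m|\leq R$. Therefore
$$\forall k\in\R^d,\qquad|F(k)|\leq\eta^R\|F'\|_\eta\leq\eta^R.$$

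Let $k$ be real. The matrix $\cD\cB(k)\cD$ maps some vector whose $\alpha_0$ component is $1$ to a vector of norm $|F(k)|$. So it has an eigenvalue in $[-\eta^R,\eta^R]$. By (\ref{eq_inv}) and Cauchy's interlacing theorem, it has at most one eigenvalue in $(-\eps^3,\eps^3)$, counted with multiplicity.

Let $g=t\eps^5/2$. For $h$ small, $2\eta^R<g/2$. By Ostrowski's theorem and Proposition \ref{prop_red}(4), $H(k)$ has exactly one eigenvalue in $(E-g,E+g)$, and it is within $2\eta^R$ of $E$. By continuity its index $p$ does not depend on $k$. Hence
$$\delta_p\leq4\eta^R=4\exp\Big(-\frac{sR}{100\,dh}\Big),\qquad\min(\gamma_{p-1},\gamma_p)\geq\frac g2\geq\ex^{-2/h}.$$
Finally $R/h\geq c\,\Omega_d(h)$ and $E\leq3\mu$. The theorem holds with $V_h=V+\sum w(x_i)+W$.
\end{demo}

\begin{demo} (of Corollary \ref{cor_sharp}).
The lower bound is Theorem \ref{thm_lower}. For the upper bound, fix a small $\lambda>0$ and let $h'=3h/\lambda$. The potential $\lambda^2V_{h'}(3x)$ is $\Z^2$-periodic and has $C^N$ norm at most $K$. Its bands for the parameter $h$ are $\lambda^2$ times those of $-h'^2\Delta+V_{h'}$.
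\end{demo}

\begin{demo} (of Theorem \ref{thm_fixed}).
Let $V^{(0)}$ be admissible, $N\geq0$ and $e_0>0$. Given an admissible $V^{(\nu-1)}$, let $c_\nu$ be its constant in Theorem \ref{thm_family}. Set $V^{(\nu)}=(V^{(\nu-1)})_{h_\nu}$, which is again admissible, and $e_\nu=\exp(-c_\nu\Omega_d(h_\nu))$. We take $h_\nu<1/\nu$ so small that
$$3e_\nu\leq\exp\big(-\omega(h_\nu)\Omega_d(h_\nu)\big),\qquad2e_\nu+\ex^{-3/h_\nu}\leq\ex^{-2/h_\nu},$$
$$\|V^{(\nu)}-V^{(\nu-1)}\|_{C^{N+\nu}}\leq2^{-\nu}\min(e_0,\dots,e_{\nu-1}).$$
Then $V^{(\nu)}$ converges in $C^\infty$ to a potential $V$ with $\|V-V^{(0)}\|_{C^N}\leq e_0$ and $\|V-V^{(\nu)}\|_\infty\leq e_\nu$. For $h=h_\nu$, replacing $V^{(\nu)}$ with $V$ moves each $E^p(k)$ by at most $e_\nu$. So $\delta_p\leq3e_\nu$, and the adjacent gaps remain at least $\ex^{-3/h_\nu}$.
\end{demo}

\section{Conclusion}

\noindent The smallest possible width of a band at bounded energy depends on the dimension as follows.
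\begin{enumerate}
\item On the line it is exponentially small in $h^{-1}$.
\item In the plane, for Lipschitz or smoother potentials, it is exponentially small in $h^{-2}$.
\item For $d\geq3$ it is smaller than in the plane, but at least $\exp(-Ch^{-2d})$.
\end{enumerate}

\noindent Three questions remain open.
\begin{enumerate}
\item What is the optimal exponent for $d\geq3$? Our construction has about $n^{2d-2}$ parameters to cancel about $R^d$ coefficients, which explains the value $3-2/d$.
\item Can a fixed analytic potential violate the bound $\ex^{-C/h}$? Can the factor $\omega(h)$ in Theorem \ref{thm_fixed} be replaced with a constant?
\item For a fixed smooth potential, does the bound $\ex^{-C/h}$ hold outside a small set of values of $h$?
\end{enumerate}

\appendix

\section{Proof of Proposition \ref{prop_well}}\label{sec_app}

\noindent We work in the variable $y=x/\sqrt h$. The integer $n$ is large, and $C$ depends only on $d$. We use three elementary facts.
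\vskip 2mm

\noindent\textbf{(a)} Let $P$ be a polynomial of degree at most $m$, $m\geq1$, and let $I$ be a cube of side $\ell$ and center $y_0$. Expanding $P$ in Legendre polynomials gives, for $\varrho\geq\ell$ and complex $y$,
$$\sup_{|y-y_0|\leq\varrho}|P(y)|\leq(C\varrho/\ell)^m|I|^{-1/2}\|P\|_{L^2(I)}.$$
In particular, if $|P|\leq1$ on $[0,1]^e$, $e\leq3$, its coefficients are at most $C^m$.
\vskip 1mm

\noindent\textbf{(b)} Let $g=P\ex^{-\lambda|y|^2}$ with $\lambda\in\{\frac12,1\}$ and $\deg P\leq2n$, and let $I\subset[0,2\sqrt n]^e$, $e\leq2$. By (a) and the inequality $(1+|y|/\sqrt n)^{2n}\leq\ex^{4n+|y|^2/4}$,
$$\forall y\in\R^e,\qquad|g(y)|\leq(C\sqrt n/\ell)^{2n}|I|^{-1/2}\|g\|_{L^2(I)}\,\ex^{-|y|^2/4}.$$

\noindent\textbf{(c)} Suppose that real functions $g_i$ have a Gram matrix at least $\lambda>0$ in $L^2(I)$, and let $\zeta\geq\mathbf 1_I$ be a smooth cutoff. Then the equations $\int Wg_i=m_i$ have a solution $W=\zeta\sum c_ig_i$, linear in $m$, with $\|c\|_2\leq\|m\|_2/\lambda$.

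\subsection{The plane}
We take $w=0$. The next lemma is a quantitative analogue, on a single level, of the injectivity of the averaging transform studied in \cite{GUW}.

\begin{lem}\label{lem_plane}
Let $d=2$. The products $\phi_j\phi_l$, indexed by the unordered pairs of elements of $\cJ$, have a Gram matrix at least $C^{-n}$ in $L^2([\sqrt n,2\sqrt n]^2)$.
\end{lem}

\begin{demo}
Let $M$ be real symmetric and $q=\sum M_{jl}\phi_j\phi_l$. By (b), it is enough to show that $\|q\|_{L^1(\R^2)}\leq1$ implies $|M_{jl}|\leq C^n$.

Define a linear form $\mathcal L$ on the polynomials of bidegree $(n,n)$ in $(z,z')\in\C^2\times\C^2$ by $\mathcal L(z^jz'^l)=\sqrt{j!\,l!}\,M_{jl}$. Let $\theta\in\R^2$ be a unit vector. The integral of $\ex^{\ii\sqrt2\lambda\theta\cdot y}$ against the product of the generating functions (\ref{eq_gen}) in $z$ and $z'$ is $\exp(z\cdot z'+\ii\lambda\theta\cdot(z+z')-\lambda^2/2)$. Taking the part of bidegree $(n,n)$, we get
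$$\ex^{\lambda^2/2}\int\ex^{\ii\sqrt2\lambda\theta\cdot y}q(y)\,\dd y=\sum_{m=0}^n\frac{(-\lambda^2)^m}{(n-m)!\,m!^2}\,\mathcal L_m,$$
where $\mathcal L_m=\mathcal L\big((z\cdot z')^{n-m}(\theta\cdot z)^m(\theta\cdot z')^m\big)$. This polynomial in $\lambda^2/n$ is bounded by $\ex^{n/2}$ on $[0,1]$. By (a),
$$|\mathcal L_m|\leq C^nn^{-m}(n-m)!\,m!^2\leq C^nn!.$$

A real symmetric $2\times2$ matrix $A$ with entries in $[0,1]$ is $\lambda_1+\lambda_2\theta\theta^T$ for some $\theta$, with $|\lambda_i|\leq4$. By the binomial formula, $|\mathcal L((z\cdot Az')^n)|\leq C^nn!$. Now
$$z\cdot Az'=A_{11}u_1+A_{22}u_2+A_{12}u_3,$$
with $u_1=z_1z_1'$, $u_2=z_2z_2'$ and $u_3=z_1z_2'+z_2z_1'$. Applying (a) in the entries of $A$, we see that $|\mathcal L|\leq C^nn!$ on every monomial of degree $n$ in $u_1,u_2,u_3$.

If $m=j_1-l_1\geq0$, then
$$z^jz'^l+z^lz'^j=u_1^{l_1}u_2^{j_2}p_m,\qquad p_m=(z_1z_2')^m+(z_2z_1')^m.$$
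Since $p_m=u_3p_{m-1}-u_1u_2p_{m-2}$, $p_m$ is a polynomial in the $u_i$ whose coefficients have total modulus at most $2^{m+1}$. Hence $\sqrt{j!\,l!}\,|M_{jl}|\leq C^nn!$. We conclude with $j!,l!\geq2^{-n}n!$.
\end{demo}

\noindent Proposition \ref{prop_well} for $d=2$ follows from Lemma \ref{lem_plane} and (c), with $\zeta$ supported in $[\sqrt n/2,3\sqrt n]^2$. Indeed $C^n\leq\ex^{C\mu/h}$, and derivatives only cost powers of $1/h$.

\subsection{Higher dimensions}
For $d\geq3$ the products of Hermite functions span too small a space. We enlarge it by inserting weak scatterers, each of which changes the amplitude of exactly one of $\phi_0,\dots,\phi_n$. They are compactly supported analogues, for finitely many levels, of the isospectral deformations of McKean and Trubowitz \cite{MT}.

Write $[f,g]=fg'-f'g$. Let $\psi_j$ be the solution of $-u''+y^2u=(2j+1)u$ with parity opposite to that of $\phi_j$ and with $[\phi_j,\psi_j]=1$. Its Cauchy data at $0$ are $\mathcal O(n)$ for $j\leq n$. By Gronwall's lemma along rays, applied to $(|y|^2+2n+1)|u|^2+|u'|^2$, the functions $\phi_j$, $\psi_j$ and their first derivatives are at most $C^n\ex^{2|y|^2/3}$ on $\C$. By (\ref{eq_herm}), $|\phi_j|+|\phi_j'|\leq C^n\ex^{-y^2/3}$ on $\R$.

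\begin{lem}\label{lem_indep}
Let $I\subset[1,2]$ be an interval of length $\ell\geq1/(10n)$. The functions $\phi_j^2$ and $\phi_j\psi_j$, $0\leq j\leq n$, have a Gram matrix at least $n^{-Cn}$ in $L^2(I)$.
\end{lem}

\begin{demo}
We use the classical Wronskian identities (see \cite{PT})
$$\big([\phi_j,\phi_l][\psi_j,\phi_l]\big)'=2(j-l)[\phi_j\psi_j,\phi_l^2],\qquad[\phi_j\psi_j,\phi_j^2]=-\phi_j^2.$$
They give
$$2\int(\phi_j\psi_j)'\phi_l^2=-2\int\phi_j\psi_j(\phi_l^2)'=\delta_{jl}.$$
Let $f=\sum(a_j\phi_j^2+b_j\phi_j\psi_j)$, with largest coefficient of modulus $1$. The $a_j$ are recovered from the even part of $f$, and the $b_j$ from its odd part, by these integrals. The integrands are at most $C^n\ex^{-y^2/3}$. So there is $\varrho=C\sqrt n$ such that $\sup_{|y-y_0|\leq\varrho}|f|\geq C^{-n}$, where $y_0$ is the center of $I$.

Let $C_1\geq1$ be the constant of (a). We have $|f|\leq C^n$ on the complex disc $|y-y_0|\leq2C_1\varrho$. So the Taylor polynomial $P$ of $f$ of degree $m$ at $y_0$ satisfies
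$$|f(y)-P(y)|\leq2C^n\Big(\frac{|y-y_0|}{2C_1\varrho}\Big)^m\quad\mbox{for }|y-y_0|\leq\varrho.$$
Applying (a) to $P$, we get
$$C^{-n}\leq(C_1\varrho/\ell)^m\ell^{-1/2}\|f\|_{L^2(I)}+4C^n2^{-m}.$$
With $m$ a large multiple of $n$, this gives $\|f\|_{L^2(I)}\geq n^{-Cn}$.
\end{demo}

\noindent\textbf{The scatterers.} Let $I\subset[1,2]$ have length $1/(2n+3)$, and let $\tilde w\in C_0^\infty(I)$ be small. Consider the solution of $-u''+(y^2+\tilde w)u=(2j+1)u$ which equals $\phi_j$ to the left of $I$. To the right of $I$ it equals $(1+a_j)\phi_j+b_j\psi_j$. By variation of the constants,
$$a_j=-\int\tilde w\phi_j\psi_j+\mathcal O(C^n\|\tilde w\|_\infty^2),\qquad b_j=\int\tilde w\phi_j^2+\mathcal O(C^n\|\tilde w\|_\infty^2).$$
By (c) and Lemma \ref{lem_indep} on the middle half of $I$, the linear part has a right inverse of norm at most $n^{Cn}$. Composing with it, we obtain a continuous map $\xi\mapsto\xi+\mathcal O(n^{Cn}\|\xi\|^2)$ near $0$ in $\R^{2n+2}$. Let $\kappa=n^{-C_2n}$ with $C_2$ large. By Brouwer's theorem on the ball of radius $2\kappa$, for any $\nu\leq n$ we can achieve
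$$a_j=\kappa\delta_{j\nu},\quad b_j=0\quad(0\leq j\leq n),\qquad\|\tilde w\|_{C^N}\leq C_Nn^{C_N}n^{-n}.$$

Divide $[1,2]$ into $2n+3$ equal consecutive intervals $I_0,I_0',I_1,\dots,I_n',I_{n+1}$. Put the scatterer of index $\nu$ in $I_\nu'$, and let $\tilde w$ now be the sum of these scatterers. Let $\tilde\phi_j$ be the solution which equals $\phi_j$ for $y\leq1$. Then
$$\tilde\phi_j=c_j^\nu\phi_j\ \mbox{ on }I_\nu,\qquad c_j^\nu=1+\kappa\ \mbox{ if }j<\nu,\qquad c_j^\nu=1\ \mbox{ if }j\geq\nu,$$
and $\tilde\phi_j=(1+\kappa)\phi_j$ for $y\geq2$. So $\tilde\phi_j$ is an eigenfunction, of norm $1+o(1)$. We set $w(x)=h\tilde w(x/\sqrt h)$. Since $\mu/(2h)\leq n\ln n\leq\mu/h$, points (1) and (2) of Proposition \ref{prop_well} hold.

\begin{lem}\label{lem_all}
The products $\tilde\phi_j\tilde\phi_l$, $0\leq j\leq l\leq n$, have a Gram matrix at least $n^{-Cn}$ in $L^2([1,2])$.
\end{lem}

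\begin{demo}
Let $M$ be real symmetric with $\|\sum M_{jl}\tilde\phi_j\tilde\phi_l\|_{L^2([1,2])}\leq1$. On $I_\nu$ this function equals $q_\nu=\sum M_{jl}c_j^\nu c_l^\nu\phi_j\phi_l$. By (b), $|q_\nu|\leq n^{Cn}$ on $\R$. Moreover
$$q_{\nu+1}-q_\nu=\kappa\,\phi_\nu g_\nu,\qquad g_\nu=(2+\kappa)M_{\nu\nu}\phi_\nu+2\sum_{l\neq\nu}M_{\nu l}c_l^\nu\phi_l.$$
The polynomial $\ex^{y^2/2}\phi_\nu$ has at most $n$ zeros, all real, and a leading coefficient at least $n^{-n}$. So $|\phi_\nu|\geq n^{-Cn}$ on some subinterval of $[1,2]$ of length $1/(3n+3)$. There $|g_\nu|\leq n^{Cn}$, and (b) gives $\|g_\nu\|_{L^2(\R)}\leq n^{Cn}$. By orthonormality, $|M_{\nu l}|\leq n^{Cn}$.
\end{demo}

\noindent\textbf{End of the proof.} Consider the functions $\prod_i(\tilde\phi_{j_i}\tilde\phi_{l_i})(y_i)$, indexed by the $d$-tuples of unordered pairs $\{j_i,l_i\}$. By Lemma \ref{lem_all}, their Gram matrix in $L^2([1,2]^d)$ is at least $n^{-Cn}$. By (c), their integrals against a function supported in $[\frac12,3]^d$ can be prescribed, at the cost of a factor $n^{Cn}\leq\ex^{C\mu/h}$.

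It remains to see that the values required in point (3) are consistent. Let $j=l$, or $(j,l)\in\cJ_1\times\cJ_2$. Any pair of elements of $\cJ$ with the same $d$-tuple is obtained by exchanging $j_i$ and $l_i$ for $i$ in a set $A$ such that $\sum_{i\in A}(l_i-j_i)=0$. If $j=l$, this changes nothing. Otherwise $l_i-j_i>0$ for all $i<d$, so $A$ is empty or is $\{1,\dots,d\}$. In both cases $\{j,l\}$ is the only pair with its $d$-tuple. After normalizing the $\tilde\phi_j$, we prescribe the value $M_{jl}$ on these tuples and $0$ on all the others. This proves Proposition \ref{prop_well}.

\end{document}
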